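\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent{\em #1:}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Ancient solutions of the Willmore flow]
{Ancient solutions of the Willmore flow\\ with energy at most $8\pi$}
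\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kuwert and Sch\"atzle proved that the Willmore flow deforms every sphere
in $\R^3$ with energy at most $8\pi$ into a round one. We study the
solutions in this class which are defined for all negative times. We show
that there are such solutions other than the round spheres, and that each
of them emerges from a round sphere of multiplicity two whose sheets are
joined by a catenoid. If this sphere has radius one, then
$8\pi-\W=\exp(-(1+o(1))\sqrt{8|t|})$ as $t\to-\infty$. The main tool is a
gradient inequality with an optimal logarithmic factor, valid for all
spheres with energy below $8\pi$. As an application we find the optimal
order of the time which the flow needs to become nearly round.
\end{abstract}
\keywords{Willmore flow; Ancient solution; \L ojasiewicz inequality; Catenoid neck}
\maketitle

\section{Introduction}

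The study of the Willmore flow began with the work of Kuwert and
Sch\"atzle \cite{KS01,KS02} and of Simonett \cite{Simonett}. Here we
consider smoothly immersed spheres $f\colon\bS^2\to\R^3$ in the energy
range
\begin{equation}\label{eqrange}
\W(f)=\frac14\int_{\bS^2}H^2\,d\mu\le 8\pi .
\end{equation}
We write $\nu$ for a unit normal, $\vec H=H\nu$ for the mean curvature
vector, and $A^\circ$ for the tracefree part of the second fundamental
form $A$. The distances of the energy from the two ends of its range are
measured by
\[
\E(f)=\int_{\bS^2}|A^\circ|^2\,d\mu=2\W(f)-8\pi
\quad\mbox{ and }\quad \D(f)=8\pi-\W(f).
\]
If $\D(f)>0$, then $f$ is an embedding \cite{LY}. The area is denoted by
$\A(f)$ and the enclosed volume by $\V(f)$. The Willmore flow is the
equation
\[
\partial_t f=-\vec W,\quad\mbox{ where }\vec W=W\nu,\quad
W=\Delta H+|A^\circ|^2H .
\]
Along the flow we have
\begin{equation}\label{eqenergy}
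\frac{d}{dt}\D=\frac12\,\delta^2,\quad\mbox{ where }\delta=\|W\|_{L^2(\mu)} .
\end{equation}
The behaviour in forward time is settled by the following result.

\begin{theorem}[{\cite[Thm.~5.2]{KS04}}]\label{thmks}
The Willmore flow of a sphere satisfying \eqref{eqrange} exists for all
positive times and converges smoothly to a round sphere.
\end{theorem}

The number $8\pi$ is optimal \cite{Blatt}. The final stage of the flow,
where $\E$ is small, is understood quantitatively: Kuwert and Scheuer
\cite{KSch} showed that area, barycenter and volume then change by at
most $C\E$. Theorem \ref{thmks} is proved by contradiction and does not
say how long the flow takes to reach this stage, or what can delay it.
These are questions about {\em ancient} solutions, that is, solutions
defined on an interval $(-\infty,T)$. By Bryant's theorem \cite{Bryant},
the only stationary solutions with \eqref{eqrange} are the round spheres.
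Hence there is no smooth unstable critical point from which an ancient
solution could start.

We show that nontrivial ancient solutions exist nevertheless, and that
they all start in the same way. We say that surfaces converge to a
{\em double sphere} if their area measures converge weakly, without loss
of mass, to twice the area measure of a round sphere. By {\em the
catenoid} we mean $\{|x'|=\cosh x_3\}$, where $x=(x',x_3)$. The notation
$a\sim b$ means $a/b\to1$.

\begin{theorem}[ancient solutions]\label{thmmain}\
\begin{itemize}
\item[\rm(a)] There is a nonstationary Willmore flow
$f\colon\bS^2\times\R\to\R^3$ of embedded spheres of revolution with
$\W<8\pi$ at all times.
\item[\rm(b)] Let $f\colon\bS^2\times(-\infty,T)\to\R^3$ be any Willmore
flow with $\W\le8\pi$ which is not a stationary round sphere. As
$t\to-\infty$, the surfaces converge to a double sphere of some radius
$r\in(0,\infty)$, and
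\begin{equation}\label{eqasym}
\log\frac1\D\sim\frac{\sqrt{8|t|}}{r^2},\qquad
\V^2\sim16\pi r^6\,\D\log\frac1\D .
\end{equation}
Moreover, put $\ve(t)=r\,\big(\D/(\pi\log\frac1\D)\big)^{1/2}$. As
$t\to-\infty$ outside a set of finite measure, the surfaces
$f(\cdot,t)/\ve(t)$ converge after rigid motions to the catenoid, locally
in $C^2$.
\end{itemize}
\end{theorem}

No symmetry and no bound on area or curvature is assumed in (b). In
particular we obtain a Liouville theorem with the best possible constant.

\begin{corollary}[Liouville theorem]\label{corliouville}
An ancient Willmore flow of spheres in $\R^3$ with $\sup_t\W<8\pi$ is a
stationary round sphere. This is false if $\sup_t\W=8\pi$.
\end{corollary}

The proof rests on an inequality of \L ojasiewicz type. It is global, and
it includes the surfaces with an arbitrarily thin neck.

\begin{theorem}[gradient inequality]\label{thmgrad}
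There is a constant $c>0$ such that every sphere $f\colon\bS^2\to\R^3$
with $\W(f)<8\pi$ satisfies
\begin{equation}\label{eqgrad}
\A(f)^2\int_{\bS^2}W^2\,d\mu\ \ge\ c\,\frac{\E(f)\,\D(f)}{\log(8\pi/\D(f))} .
\end{equation}
\end{theorem}

In the last section we show that the logarithm cannot be improved, and
that Theorem \ref{thmks} has the following sharp quantitative form. A
sphere of unit area becomes nearly round within the time
$C\log^2(8\pi/\D)$.

\begin{remark}
One expects the solution in (b) to be unique up to similarities and time
translations, and hence rotationally symmetric. We do not prove this. Our
result is of the type obtained in \cite{ADS} for mean curvature flow, where
the asymptotics are determined, and it stops short of a uniqueness theorem
such as \cite{DHS}. Higher genus and higher codimension are not treated.
\end{remark}

We are not aware of earlier classification results for ancient Willmore
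flows. The double sphere with a catenoid neck is known from a different
problem, the minimization of $\W$ with small isoperimetric ratio; see
Schygulla \cite{Schy} and Kuwert and Li \cite{KL}. Related configurations
appear in \cite{MBS,SSW}. For mean curvature flow, Chen and Sun \cite{CS}
found a solution which converges forward in time to a double plane. Near a
smooth Willmore surface, a gradient inequality is due to Chill,
Fa\v sangov\'a and Sch\"atzle \cite{CFS}. Near simple bubble trees, such
inequalities were proved for the $H$-functional and for harmonic maps in
\cite{MRS,Rupflin}, where logarithmic factors also occur.

As in \cite{KSch}, we test the Willmore operator with conformal Killing
fields. We do this on each side of the neck separately, using the
conservation laws of \cite{Riviere,Bernard}. One of the resulting fluxes
measures the size of the neck; Kuwert and Li \cite{KL} used it in this way
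to estimate a Lagrange multiplier. We show that a second flux measures the
difference between the curvatures of the two sheets, divided by a
logarithm. The monotonicity formula bounds $\D$ by the neck size times
this difference. No approximate solution is constructed, and the
linearized flow is not used.

Section \ref{secknown} collects known facts. We prove Theorem
\ref{thmgrad} in Section \ref{secgrad} and Theorem \ref{thmmain} in
Section \ref{secmain}. Section \ref{secappl} contains the applications.

\section{Known estimates}\label{secknown}

We identify an embedded surface with its image $\Sigma$, write $x$ for the
position vector, and put $B_\rho=B_\rho(0)$. For $y\in\R^3$ and $a\ge0$ let
\[
\phi_{y,a}=\frac H2+\frac{2\la x-y,\nu\ra}{a^2+|x-y|^2},\qquad
\phi_y=\phi_{y,0},\qquad\phi_\infty=\frac H2 .
\]
The monotonicity formula \cite{LY,Simon} can be written as
\begin{equation}\label{eqmono}
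\Delta\log\big(a^2+|x-y|^2\big)
=\frac{4a^2}{(a^2+|x-y|^2)^2}+\phi_{y,a}^2-\frac{H^2}{4}.
\end{equation}
For $a=0$ and $y\in\Sigma$, the first term on the right is replaced by
$4\pi$ times the Dirac mass at $y$. For closed connected surfaces with
$\W\le8\pi$ one has \cite[Sec.~1]{Simon}
\begin{gather}
\mu(B_\rho(y))\le8\pi\rho^2,\qquad
C^{-1}\A\le(\diam\Sigma)^2\le C\A,\label{eqdiam}\\
1\le C\Big(\rho^{-2}\mu(B_\rho(y))+\int_{B_\rho(y)}H^2\,d\mu\Big)
\quad\mbox{ for }y\in\Sigma .\label{eqlower}
\end{gather}
A M\"obius transformation $\Phi$ preserves $|A^\circ|^2d\mu$, $\phi_y^2\,d\mu$
and $\la\vec W,X\ra\,d\mu$, if the point $y$ and the vector field $X$ are
transformed as well. Thus $|W|$ is multiplied by $|D\Phi|^{-3}$, where
$|D\Phi|$ is the conformal factor. On a closed surface,
\begin{equation}\label{eqkilling}
\int_\Sigma\la\vec W,X\ra\,d\mu=0\quad
\mbox{ for every conformal Killing field }X .
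\end{equation}

\begin{theorem}[{\cite[Thms.~2.9, 2.10]{KS01}, \cite[Sec.~2]{KSch}}]\label{thmcurv}
There are $\ve_0\in(0,1)$ and $C<\infty$ with the following properties.
\begin{itemize}
\item[\rm(a)] If a properly immersed surface satisfies
$\int_{B_\rho(y)}|A|^2\,d\mu<\ve_0$, then
\[
\sup_{B_{\rho/2}(y)}|A|^2\le C\|A\|_{L^2(B_\rho(y))}
\big(\|W\|_{L^2(B_\rho(y))}+\rho^{-2}\|A\|_{L^2(B_\rho(y))}\big).
\]
\item[\rm(b)] A sphere with $\E<\ve_0$ satisfies $\E\le C\A^2\delta^2$.
\end{itemize}
\end{theorem}

Let $\varrho(\Sigma)$ be the largest radius such that
$\int_{B_\varrho(y)}|A|^2\,d\mu\le\ve_0/2$ for all $y$. For $\ve_0$ small,
the flow starting at $\Sigma$ exists for the time $c\varrho^4$, and all
derivatives of the curvature are bounded at positive times in this
interval. Flows with such bounds and with bounded area subconverge
smoothly, up to translations and reparametrizations
\cite[Thm.~1.2]{KS02}, \cite[Thms.~3.5, 4.2]{KS01}. We also use that the
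flow is unique and depends continuously on smooth initial data.

\begin{theorem}[{\cite{Bryant}, \cite[Secs.~4, 5]{KS04}}]\label{thmbryant}
A Willmore sphere in $\R^3$ is round or has $\W\ge16\pi$. Let $N$ be a
noncompact, properly immersed Willmore surface in $\R^3$ with
$\int_N|A|^2\,d\mu<\infty$ and with density less than two at infinity. Then
its inversion at a point outside $N$ extends to a smooth closed Willmore
surface.
\end{theorem}

The next lemma is the blowup argument of \cite{KS04}, with the limiting
case $8\pi$ included.

\begin{lemma}\label{lemneck}
Let $\Sigma_j$ be spheres with $\W<8\pi$ and $\varrho_j^2\delta_j\to0$.
After similarities with factors comparable to $1/\varrho_j$, a subsequence
converges locally in $C^2$ to a round sphere or to the catenoid, and $H$ is
locally bounded in $W^{2,2}$. In the first case $\E\to0$, and in the second
case $\D\to0$.
\end{lemma}

\begin{proof}
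Rescale to $\varrho_j=1$, and translate so that
$\int_{\overline{B_1}}|A|^2\,d\mu\ge\ve_0/2$. By Theorem \ref{thmcurv}(a),
$A$ is uniformly bounded. The equation $\Delta H=W-|A^\circ|^2H$ gives local
bounds for $H$ in $W^{2,2}$, and Schauder theory gives $C^{2,\alpha}$ bounds
for local graph representations. Using \eqref{eqdiam}, we obtain as a limit
a properly immersed Willmore surface of genus zero with finite total
curvature. It has a component $N$ which is not a plane. If $N$ is compact,
it is the whole limit, and it is round by Theorem \ref{thmbryant}.

Otherwise let $\theta\ge1$ be the density of $N$ at infinity, and take $y$
outside the limit. By \eqref{eqmono},
\[
\W(N)+4\pi\theta=\int_N\phi_y^2\,d\mu\le
\liminf_{j\to\infty}\int_{\Sigma_j}\phi_y^2\,d\mu
=\liminf_{j\to\infty}\W(\Sigma_j)\le8\pi .
\]
If $\theta<2$, then by Theorem \ref{thmbryant} the inversion of $N$ is a
round sphere and $N$ is a plane, a contradiction. Hence $\theta=2$, $N$ is
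minimal, and $\D\to0$. There is no other component, since it would
contribute at least $4\pi$. If $N$ has $k\in\{1,2\}$ ends, its total Gau\ss\
curvature is $-2\pi k$ by \cite{JM}. This is a multiple of $4\pi$, so $k=2$,
and $N$ is a catenoid \cite[\S9]{Oss}.
\end{proof}

\begin{lemma}\label{lemhaus}
If spheres with $\W<8\pi$ converge to a double sphere, then they also
converge in Hausdorff distance.
\end{lemma}

\begin{proof}
Let the limit be $\partial B_a(y)$. Integrating \eqref{eqmono} shows that
$\int\phi_{y,a}^2\,d\mu\to0$. Outside any neighbourhood of the limit, both
the area and $\int H^2\,d\mu$ therefore tend to zero. Now use
\eqref{eqlower}.
\end{proof}

\section{Proof of Theorem \ref{thmgrad}}\label{secgrad}

We need two of the conservation laws, compare \cite{Bernard,Riviere}. The
functions $H$, $n$ and $m$ below are the components of the conformal Gau\ss\
map.

\begin{lemma}\label{lemflux}
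For $z\in\R^3$ put $n=\nu+\frac H2(x-z)$ and
$m=\la x-z,\nu\ra+\frac H4|x-z|^2$. Then
\begin{align}
\la\vec W,x-z\ra&=\diver(m\nabla H-H\nabla m),\label{eqdil}\\
\la\vec W,|x|^2e_3-2x_3x\ra&=4\diver(n_3\nabla m-m\nabla n_3)
\quad\mbox{ if }z=0.\label{eqspec}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal L=\Delta+|A^\circ|^2$. From $\Delta x=H\nu$ and
$\Delta\nu=-\nabla H-|A|^2\nu$ we obtain
\[
\mathcal LH=W,\qquad\mathcal Ln=\tfrac12W\,(x-z),\qquad
\mathcal Lm=\tfrac14W|x-z|^2 .
\]
Now compute $m\mathcal LH-H\mathcal Lm$ and $n_3\mathcal Lm-m\mathcal Ln_3$.
\end{proof}

The following proposition contains all our estimates for a fixed time.
From now on we abbreviate
\[
\lambda=\log(1/\D).
\]

\begin{proposition}\label{propstatic}
Let $\Sigma_j$ be spheres with $0<\D\to0$ and $\A\delta\to0$. Then a
subsequence has the following properties.
\begin{itemize}
\item[\rm(i)] $\D\le C\lambda\,\A^2\delta^2$, with $C$ independent of $j$.
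\item[\rm(ii)] If $\lambda\A\delta\to0$, then after similarities $\Sigma_j$
converges to a double sphere, and $\V\to0$.
\item[\rm(iii)] If $\Sigma_j$ converges to a double sphere of radius one, then
\[
\delta^2\ge(8-o(1))\,\D/\lambda\quad\mbox{ and }\quad
\V^2\ge(16\pi-o(1))\,\D\lambda .
\]
If in addition $\V^2\sim16\pi\D\lambda$, then
$(\pi\lambda/\D)^{1/2}\,\Sigma_j$ converges after rigid motions to the
catenoid, locally in $C^2$.
\end{itemize}
\end{proposition}

\begin{proof}
We pass to subsequences freely and omit the index $j$. The symbol $o(1)$
refers to $j\to\infty$.

\step{Normalization}
We have $\varrho^2\le C\A$ by \eqref{eqdiam}. So Lemma \ref{lemneck}
provides, after a rigid motion, numbers $\ve>0$ such that $\Sigma/\ve$
converges to the catenoid. Let $q\in\Sigma$ have maximal distance from the
origin, and dilate so that $|q|=2$. Then $\A$ is bounded from above and
below, and $\ve,\delta\to0$. With $I(x)=x/|x|^2$ define
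$\Phi(x)=I(I(x)-I(q))$. Then $\Phi(0)=0$, $D\Phi(0)={\rm Id}$,
$\Phi(q)=\infty$, $\Phi(\infty)=-q$, and
\begin{equation}\label{eqPhi}
|D\Phi(x)|=\frac{4}{|x-q|^2},\qquad|\Phi(x)|=\frac{2|x|}{|x-q|} .
\end{equation}
The surface $M=\Phi(\Sigma\setminus\{q\})$ has one planar end, and $M/\ve$
converges to the catenoid as well. Curvatures now refer to $M$, while $\D$,
$\delta$ and $\V$ continue to refer to $\Sigma$. By \eqref{eqmono} and
conformal invariance,
\begin{equation}\label{eqM}
\frac14\int_MH^2\,d\mu=4\pi-\D,\qquad\int_M|A^\circ|^2\,d\mu=8\pi-2\D,
\end{equation}
and for every $a\ge0$
\begin{equation}\label{eqM2}
\int_M\Big(\frac{4a^2}{(a^2+|x|^2)^2}+\phi_{0,a}^2\Big)\,d\mu=8\pi-\D .
\end{equation}
In particular $\mu(M\cap B_\rho)\le8\pi\rho^2$. Since $|D\Phi|\ge1/4$ on
$\Sigma$, we also have $\|W\|_{L^2(M)}\le16\delta$.

\step{Energy estimate}
Let $\gamma\subset M\cap\{x_3=0\}$ be the closed curve which corresponds to
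the waist of the catenoid. It divides $M$ into a compact disc $M_-$ and an
unbounded part $M_+$. After a reflection we may assume that $M_-$ lies below
$\gamma$ near $\gamma$. The length of $\gamma$ is $(2\pi+o(1))\ve$, and the
exterior conormal $\eta$ of $M_-$ tends to $e_3$. As $\gamma$ links the
$x_3$-axis, $M_-$ contains a point $y=y_3e_3$, and $|y|/\ve\to\infty$.
Integrating \eqref{eqmono} over $M_-$ and using \eqref{eqM}, we find
\[
\D+\frac14\int_{M_+}H^2\,d\mu+\int_{M_-}\phi_y^2\,d\mu
=2\int_\gamma\frac{\la x-y,\eta\ra}{|x-y|^2}
=-(4\pi+o(1))\,\frac{\ve}{y_3} .
\]
Thus $y=-2Re_3$ for some $R>0$. We introduce
\[
\sigma=\sqrt{\ve/R}\to0,\qquad L=\log\frac1\sigma,\qquad
r_0=\sqrt{\ve R}=\frac\ve\sigma=\sigma R .
\]
The above identity becomes
\begin{equation}\label{eqLY}
\D+\frac14\int_{M_+}H^2\,d\mu+\int_{M_-}\phi_y^2\,d\mu=(2\pi+o(1))\,\sigma^2 .
\end{equation}
In particular $L\le\lambda/2+C$. Define $\alpha,\beta\ge0$ by
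\[
\alpha(\rho)^2=\frac12\int_{M\cap B_\rho}H^2\,d\mu,\qquad
\beta(\rho)^2=\int_{M\setminus B_\rho}|A^\circ|^2\,d\mu .
\]
Since $|H|\le2|\phi_y|+4/R$ in $B_R$, we obtain from \eqref{eqLY}
\begin{equation}\label{eqalpha}
\alpha(\rho)\le C(\sigma+\rho/R)\le C(\ve/\rho+\rho/R)
\quad\mbox{ for }\rho\le R .
\end{equation}

\step{Curvature estimate}
Call a sequence of radii $\rho^*$ {\em admissible} if $\rho^*/\ve\to\infty$,
$\rho^*/R\to0$ and $(\rho^*)^2\delta$ is bounded. Fix such a sequence and put
\[
\omega(\rho)=\rho\sup_{M\cap(B_{2\rho}\setminus B_{\rho/2})}|A| .
\]
On the catenoid, $\int|A^\circ|^2=\int\phi_0^2=8\pi$. By \eqref{eqM} and
\eqref{eqM2}, the integral of $|A^\circ|^2+\phi_0^2$ over
$M\setminus B_\rho$ therefore tends to zero whenever $\rho/\ve\to\infty$.
Hence for a large fixed $\Lambda$, large $j$ and
$\Lambda\ve\le\rho\le10\rho^*$, Theorem \ref{thmcurv}(a) applies and gives
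\begin{equation}\label{eqomega}
\omega(\rho)^2\le C\big(\beta(\rho/4)+\alpha(4\rho)\big).
\end{equation}
If $\rho/\ve\to\infty$ in this range, then $M/\rho$ subconverges away from
the origin to planes. These pass through the origin, because $\phi_0$
vanishes on them. For $\Lambda$ large it follows that, in the whole range,
$\alpha$, $\beta$ and $\omega$ are small, and $M$ meets $\partial B_\rho$
transversally in curves $C^1$-close to great circles. By continuity in
$\rho$ there are exactly two curves $\gamma_\pm\subset M_\pm$, and
$M\cap B_\rho$ is an annulus. The normal varies by at most $C\omega$ along
$\gamma_\pm$, so that each curve has length at most $2\pi\rho(1+C\omega)$.

The Gau\ss\ equation $|A^\circ|^2=\frac12H^2-2K$ and \eqref{eqM} yield
\[
2\D+\alpha^2+\beta^2=2\Big(4\pi+\int_{M\cap B_\rho}K\,d\mu\Big).
\]
Modulo $4\pi$, the integral of $K$ equals the sum of the signed areas
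enclosed by the short loops $\nu(\gamma_\pm)\subset\bS^2$. As the left hand
side is small, the bracket is equal to this sum. By the isoperimetric
inequality, a loop of small length $\ell$ encloses signed area at most
$(1+C\ell^2)\ell^2/4\pi$. If $\tau$ is the unit tangent of $\gamma_\pm$,
then $|\partial_\tau\nu|\le|H|/2+|A^\circ|/\sqrt2$, and we obtain
\[
\alpha^2+\beta^2\le(1+C\omega)\,\rho\int_{\gamma_+\cup\gamma_-}
\Big(\frac{|H|}{2}+\frac{|A^\circ|}{\sqrt2}\Big)^2 .
\]
Let a dot denote $\rho\,d/d\rho$. The coarea formula and the Minkowski and
Cauchy--Schwarz inequalities give
\[
\alpha^2+\beta^2\le(1+C\omega)\Big(\sqrt{\alpha\dot\alpha}
+\sqrt{-\beta\dot\beta}\Big)^2
\le(1+C\omega)(\alpha+\beta)(\dot\alpha-\dot\beta).
\]
Since $\alpha^2+\beta^2\ge(\alpha+\beta)(\beta-\alpha)$, the function
$\psi=\beta-\alpha$ satisfies
\begin{equation}\label{eqode}
\dot\psi\le-\frac{\psi}{1+C\omega} .
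\end{equation}
Using only $C\omega\le1$, we get $\psi\le C(\ve/\rho)^{1/2}$. By
\eqref{eqalpha} and \eqref{eqomega} this implies
\[
\omega(\rho)\le C(\ve/\rho)^{1/4}+C(\rho/R)^{1/2}.
\]
Thus $\int\omega\,d\rho/\rho\le C$, and a second application of
\eqref{eqode} gives $\psi\le C\ve/\rho$.

Integrating the bound for $\omega$ also shows that the tangent planes stay
almost horizontal. After enlarging $\Lambda$ we arrive at the following
picture. In the cylinder $\{|x'|,|x_3|\le\rho^*\}$, the surface $M$ consists
of a piece in $\{|x'|\le\Lambda\ve\}$, which is close to the scaled catenoid,
and of the graphs of two functions $u_+>u_-$ on
$\{\Lambda\ve\le|x'|\le\rho^*\}$. The graphs belong to $M_\pm$, and for
$r=|x'|$ we have, uniformly in $r$,
\begin{gather}
r^{-1}|u_\pm|+|Du_\pm|+r|D^2u_\pm|\le C(\ve/r)^{1/4}+o(1),\label{eqC2}\\
\|D^2u_\pm\|_{L^2(r\le|x'|\le2r)}\le C(\ve/r+r/R).\label{eqL2}
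\end{gather}

\step{Height estimate}
On both graphs we use the upward normal. Put $k_+=0$ and $k_-=-2$. On the
lower graph we have $H=2\phi_y-\frac2R\big(\nu_3+O(|x|/R)\big)$. Hence
\eqref{eqLY} and \eqref{eqC2} imply, on the graph of $u_\pm$,
\begin{equation}\label{eqH}
\|H-k_\pm/R\|_{L^2(\Lambda\ve\le|x'|\le r)}\le C\sigma+o(r/R).
\end{equation}
We integrate the equation $\diver\big(Du/\sqrt{1+|Du|^2}\big)=H$ over this
annulus. By convergence to the catenoid, the flux through $|x'|=\Lambda\ve$
is $\pm(2\pi+o(1))\ve$. A constant vector has no flux, so we may subtract the
mean value of $Du$ when estimating the nonlinear part. By the trace
inequality, the flux through $|x'|=r$ then differs from that of $Du$ by at
most
\[
C\sup|Du|^2\cdot r\,\|D^2u\|_{L^2},
\]
where both norms are taken on $\{r\le|x'|\le2r\}$. Let $\bar u_\pm(r)$ be
the mean value of $u_\pm$ on $|x'|=r$. By \eqref{eqC2}--\eqref{eqH},
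\begin{equation}\label{eqmean1}
r\,\bar u_\pm'(r)=\pm\ve+\frac{k_\pm r^2}{2R}
+O\big(\sigma r+\ve^{3/2}r^{-1/2}\big)+o\Big(\ve+\frac{r^2}{R}\Big),
\end{equation}
and after integration
\begin{equation}\label{eqmean2}
\bar u_\pm(r)=\pm\ve\log\frac r\ve+\frac{k_\pm r^2}{4R}+O(\ve+\sigma r)
+o\Big(\ve\log\frac r\ve+\frac{r^2}{R}\Big).
\end{equation}

\step{Flux estimates}
Define
\[
F=\int_{M_-}\la\vec W,e_3\ra\,d\mu,\qquad
Z=\int_{M_-}\la\vec W,|x|^2e_3-2x_3x\ra\,d\mu .
\]
By \eqref{eqPhi}, the two vector fields pull back under $\Phi$ to conformal
Killing fields of length $|x-q|^2/4$ and $|x|^2$. By \eqref{eqkilling}, each
flux can be computed on either half of $\Sigma$. Therefore
\begin{equation}\label{eqFZ}
8|F|+2|Z|\le\int_\Sigma|W|\,\big(|x-q|^2+|x|^2\big)\,d\mu\le C\delta,
\end{equation}
where the integrand refers to $\Sigma$. We claim that
\begin{equation}\label{eqclaim}
Z=(8\pi+o(1))\,\ve\quad\mbox{ and }\quad\frac{2\pi}{RL}\le|F|+o(\delta).
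\end{equation}

On the catenoid $(\cosh s\,e^{i\varphi},s)$ we have $n_3=\tanh s$ and
$m=s\tanh s-1$, so that $n_3\partial_sm-m\,\partial_sn_3=1$. The $W^{2,2}$
bound for $H$ allows us to pass to the limit in the boundary integral over
$\gamma$ given by \eqref{eqspec}. This proves the first claim. In particular
$\ve\le C\delta$.

The second claim is trivial if $R\delta$ is bounded from below, since
$L\to\infty$. So assume that $R\delta\to0$. Then $r_0^2\le CR\delta\to0$,
and there is an admissible $\rho^*$ with $\rho^*/r_0\to\infty$. Let $p_\pm$
be the mean value of $Du_\pm$ on $\{r_0\le|x'|\le2r_0\}$. For
$\xi\in\R^2\setminus\{0\}$ put
\[
v_\pm(\xi)=\frac{u_\pm(r_0\xi)-\bar u_\pm(r_0)-r_0\,p_\pm\cdot\xi}{\ve},
\qquad h_\pm(\xi)=R\,H\big(r_0\xi,u_\pm(r_0\xi)\big).
\]
By \eqref{eqL2}, $v_\pm$ is locally bounded in $W^{2,2}$. By \eqref{eqC2},
the rescaled metrics $g$ converge locally in $C^1$ to the Euclidean metric,
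and $r_0|A|\to0$. By \eqref{eqH}, $\limsup\|h_\pm-k_\pm\|_{L^2(E)}\le C$ for
all compact $E\subset\R^2\setminus\{0\}$, with $C$ independent of $E$.
Furthermore
\[
\Delta_gh_\pm=Rr_0^2\,W-r_0^2|A^\circ|^2h_\pm\to0\quad\mbox{ in }L^2_{loc},
\]
since the first term has norm at most $CRr_0\delta$. Thus $h_\pm-k_\pm$
converges in $W^{1,2}_{loc}$ to a harmonic function on the punctured plane
which belongs to $L^2(\R^2)$. Such a function is zero, as one sees from its
Fourier series. Hence $h_\pm\to k_\pm$.

The weak limit $v$ of $v_\pm$ solves $\Delta v=k_\pm$. Its circular means
therefore satisfy $\rho\,\bar v'(\rho)={\rm const}+k_\pm\rho^2/2$. Using
\eqref{eqmean1} and letting $\rho\to0$, we see that the constant is $\pm1$.
Now let $z_\pm=\bar u_\pm(r_0)e_3$, and let $m_\pm$ be the function from
Lemma \ref{lemflux} with $z=z_\pm$, on the graph of $u_\pm$. In the variable
$\xi$,
\[
\frac{m_\pm}{\ve}=\frac{v_\pm-\xi\cdot Dv_\pm}{\sqrt{1+|Du_\pm|^2}}
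+\frac{h_\pm}{4}\,\frac{|x-z_\pm|^2}{r_0^2}
\ \rightharpoonup\ \hat m_\pm:=v-\xi\cdot Dv+\frac{k_\pm}{4}|\xi|^2
\]
weakly in $W^{1,2}_{loc}$. The circular mean of $\hat m_\pm$ is
$\pm\log|\xi|+{\rm const}$.

Let $N$ be the part of $M$ in the cylinder where $|x'|\le2r_0$. Choose
cutoff functions $\chi_\pm$ on $M$ which are equal to $1$ on
$M_-\setminus N$ and to $0$ on $M_+\setminus N$. The function $\chi_\pm$
varies only on the graph of $u_\pm$ over $1\le|\xi|\le2$, where it is a fixed
function of $|\xi|$. Both functions have compact support, and \eqref{eqdil}
gives
\begin{align*}
\frac1{\sigma^2}\int_M\chi_\pm\la\vec W,x-z_\pm\ra\,d\mu
&=\frac R\ve\int_M\la\nabla\chi_\pm,H\nabla m_\pm-m_\pm\nabla H\ra\,d\mu\\
&\to k_\pm\int_{\R^2}D\chi_\pm\cdot D\hat m_\pm\,d\xi=-2\pi k_\pm .
\end{align*}
We subtract these two relations. The field
$\chi_-(x-z_-)-\chi_+(x-z_+)$ vanishes on $M_+\setminus N$ and equals
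$z_+-z_-$ on $M_-\setminus N$. By \eqref{eqmean2} we have
$z_\pm=\pm(1+o(1))\,\ve L\,e_3$. Hence
\begin{equation}\label{eqpoho}
(2+o(1))\,\ve LF=(4\pi+o(1))\,\sigma^2
+O\Big(\int_N|W|\big(|\la x,\nu\ra|+\ve L\big)\,d\mu\Big).
\end{equation}
To estimate the last term, note that $w=u_\pm-x'\cdot Du_\pm$ satisfies
$|Dw|\le r|D^2u_\pm|$ and $|\la x,\nu\ra|\le|w|$. By \eqref{eqL2} and the
Poincar\'e inequality, on a dyadic annulus of radius $r\le2r_0$ the function
$w$ differs from its mean value by at most $C\ve r$ in $L^2$. The mean values
on consecutive annuli differ by at most $C\ve$. There are at most $CL$ such
annuli, and $|\la x,\nu\ra|\le C\ve$ on the central piece. Hence
$\|\la x,\nu\ra\|_{L^2(N)}\le C\ve Lr_0$, and the last term in
\eqref{eqpoho} is $O(\delta r_0\ve L)=o(\delta\ve L)$. Since
$\sigma^2=\ve/R$ and $|F|\le C\delta$, this proves \eqref{eqclaim}.

\step{Proof of {\rm(i)}}
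Combining \eqref{eqLY}, \eqref{eqFZ} and \eqref{eqclaim}, we obtain
\begin{equation}\label{eqD}
\D\le(2\pi+o(1))\,\frac\ve R\le\frac{L}{8\pi}\big(|F||Z|+o(\delta^2)\big).
\end{equation}
As $|F|+|Z|\le C\delta$ and $L\le\lambda/2+C$, this gives (i).

\step{Proof of {\rm(ii)}}
By \eqref{eqclaim} we have $1/R\le CL\delta\to0$. The rest of this step uses
only $R\to\infty$. There is an admissible $\rho^*\to\infty$, so by
\eqref{eqC2} the surfaces $M$ converge to the plane $\{x_3=0\}$ with
multiplicity two. By \eqref{eqdiam}, no area of $\Sigma$ concentrates at $q$.
Hence $\Sigma$ converges to twice the preimage of this plane under the limit
of $\Phi$. The preimage contains $0$ and $\lim q$, and it lies in
$\overline{B_2}$. It is therefore the sphere with diameter $[0,\lim q]$, and
$q\to\pm2e_3$.

The surface $M$ divides the cylinder into the thin region between the graphs
and a second region, which contains $-q=\Phi(\infty)$. So inside the
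cylinder, the domain enclosed by $\Sigma$ corresponds to the thin region.
The preimage of the complement of the cylinder shrinks to a point. Thus
$\V\to0$.

\step{Proof of {\rm(iii)}}
By Lemma \ref{lemhaus}, the factor of the dilation in our normalization tends
to $1$, and the limit sphere has the diameter $[0,\lim q]$. On this sphere
$|x-q|^2+|x|^2=4$ in the limit. Hence \eqref{eqFZ} gives
\[
64|F||Z|\le(8|F|+2|Z|)^2\le(128\pi+o(1))\,\delta^2 .
\]
By \eqref{eqD} we get
$\D\le(\frac14+o(1))L\delta^2\le(\frac18+o(1))\lambda\delta^2$, which is the
first inequality.

Next we show that $R\to\infty$. The surfaces $M$ converge to a double plane
through the origin. By \eqref{eqM2}, it follows that
$\int_M\phi_{0,a}^2\,d\mu\to0$ for each $a>0$. Letting $a\to\infty$, we
conclude that $H\to0$ in $L^2$ on bounded sets. If $R$ were bounded, then
\eqref{eqH} would give $\|H\|_{L^2(B_{2\rho^*})}\ge c\rho^*/R-C\sigma$ for all
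admissible $\rho^*$. This is impossible when $\rho^*/R\to0$ sufficiently
slowly.

The description in the proof of (ii) is now available. As
$|D\Phi^{-1}(x)|=4/|x+q|^2$, we have for each fixed $b>1$
\[
\V\ge(1-o(1))\int_{1/b\le|x'|\le b}(u_+-u_-)
\Big(\frac{4}{4+|x'|^2}\Big)^3dx' .
\]
The weight has integral $2\pi$ over $\R^2$, and its product with $|x'|^2$ has
integral $8\pi$. We insert \eqref{eqmean2}, observe that
$\sigma=o(\ve\log\frac1\ve+\frac1R)$, and let $b\to\infty$. This yields
\begin{equation}\label{eqV}
\V\ge(4\pi-o(1))\Big(\ve\log\frac1\ve+\frac1R\Big).
\end{equation}
On the other hand $\D\lambda\le(4\pi+o(1))\sigma^2L$ by \eqref{eqLY}. If
$R>1/\ve$, then $\sigma<\ve$ and $\sigma^2L\le\ve^2\log\frac1\ve=o(\V^2)$. If
$R\le1/\ve$, then $L\le\log\frac1\ve$, and hence
\[
\Big(\ve\log\frac1\ve+\frac1R\Big)^2\ge4\sigma^2\log\frac1\ve\ge4\sigma^2L .
\]
In both cases $\V^2\ge(16\pi-o(1))\D\lambda$.

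Finally let $\V^2\sim16\pi\D\lambda$. Then we are in the second case, and all
inequalities are asymptotically equalities. Thus
$\ve\log\frac1\ve\sim1/R\sim\V/8\pi$. It follows that
$\log\frac1\ve\sim\log\frac1\V\sim\lambda/2$, and
$\ve^2\sim\V^2/(4\pi\lambda)^2\sim\D/(\pi\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgrad}]
Suppose that \eqref{eqgrad} fails with $c=1/j$ for spheres $\Sigma_j$. Then
$\A\delta\to0$, and by Lemma \ref{lemneck} a subsequence satisfies $\E\to0$ or
$\D\to0$. The first case contradicts Theorem \ref{thmcurv}(b). The second
contradicts Proposition \ref{propstatic}(i).
\end{proof}

\section{Proof of Theorem \ref{thmmain}}\label{secmain}

For a $C^1$ function $\psi$ on $\R^3$, the first variation formulas give
\begin{equation}\label{eqvar}
\frac{d}{dt}\int\psi\,d\mu=-\int\la\nabla\psi-\psi\vec H,\vec W\ra\,d\mu,
\qquad\Big|\frac{d}{dt}\V\Big|\le\A^{1/2}\delta .
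\end{equation}
The gradient inequality bounds the length of a trajectory in the usual way.

\begin{lemma}\label{lemlength}
Along a Willmore flow of spheres with $\W<8\pi$ we have, for $t_1<t_2$,
\[
C^{-1}\le\frac{\A(t_1)}{\A(t_2)}\le C,\qquad
\int_{t_1}^{t_2}\delta\,dt\le C\A(t_2)
\Big(\D(t_2)\log\frac{8\pi}{\D(t_2)}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eqenergy}, \eqref{eqgrad} and $\E=8\pi-2\D$,
\[
\int_{t_1}^{t_2}\frac\delta\A\,dt
\le C\int_0^{\D(t_2)}\Big(\frac{\log(8\pi/s)}{s(4\pi-s)}\Big)^{1/2}ds
\le C\Big(\D(t_2)\log\frac{8\pi}{\D(t_2)}\Big)^{1/2}\le C .
\]
By \eqref{eqvar} we have $|\frac{d}{dt}\log\A|\le C\delta/\A$, and both claims
follow.
\end{proof}

We first prove part (b). Let $f$ be an ancient solution as in the theorem.

\step{The backward limit}
If $\W=8\pi$ at some time, then the flow is stationary before that time,
which contradicts Theorem \ref{thmbryant}. After a time translation we may
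thus assume that $4\pi<\W<8\pi$ for $t\le0$. By Lemma \ref{lemlength}, the
area is bounded from above and below, and
\[
\ell(t)=\int_{-\infty}^t\delta\,ds<\infty .
\]
If $\D$ were bounded from below, then \eqref{eqgrad} would give
$\frac{d}{dt}\D\ge c>0$ for all $t\le0$, which is impossible. Hence $\D\to0$ as
$t\to-\infty$. By \eqref{eqvar}, the volume has a limit, and the area measures
are Cauchy with respect to test functions bounded in $C^1$. Thus they converge
weakly, without loss of mass.

There are times $t_j\to-\infty$ with $\lambda\delta\to0$. Otherwise we would
have $\lambda^2\frac{d}{dt}\D\ge c>0$ near $-\infty$, although $\log^2(1/s)$
is integrable at $s=0$. By Proposition \ref{propstatic}(ii), the limit is a
double sphere, and $\V\to0$. Passing to $r^{-1}f(\cdot,r^4t)$, we assume that
its radius is one. From now on $o(1)$ refers to $t\to-\infty$.

\step{Upper bounds}
Let $\theta>0$ be small. By Proposition \ref{propstatic}(iii), there are
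$t_\theta<0$ and $\delta_\theta>0$ such that
\begin{equation}\label{eqgood}
\delta^2\ge(8-\theta)\,\D/\lambda,\qquad\V^2\ge(16\pi-\theta)\,\D\lambda
\end{equation}
whenever $t\le t_\theta$ and $\delta(t)\le\delta_\theta$. For very negative
$t$, the first inequality is trivially true also when $\delta>\delta_\theta$.
Hence $\delta^2\ge(8-o(1))\D/\lambda$. By \eqref{eqenergy} we have
\begin{equation}\label{eqlambda}
\frac{d}{dt}\lambda^2=-\frac{\lambda\delta^2}{\D},
\end{equation}
and therefore $\lambda^2\ge(8-o(1))|t|$. Moreover
$\delta\,dt=2\,d\D/\delta$, so that
\begin{equation}\label{equpper}
\begin{split}
\ell&\le(1+o(1))\int_0^\D\Big(\frac{\log(1/s)}{2s}\Big)^{1/2}ds
=(1+o(1))\sqrt{2\D\lambda},\\
\V&\le(1+o(1))\sqrt{8\pi}\;\ell .
\end{split}
\end{equation}

\step{Lower bounds}
Given $t$, let $t'\ge t$ be the first time with
$\delta(t')\le\delta_\theta$. As $\delta^2$ is integrable, $t'-t$ is bounded
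as $t\to-\infty$. On $[t,t']$ we have $\delta\le\delta^2/\delta_\theta$, and
so $|\V(t')-\V(t)|\le C\D(t')/\delta_\theta$. This is of lower order than
$\sqrt{\D\lambda}\,(t')$. We apply \eqref{eqgood} at time $t'$ and use that
$\D\lambda$ is increasing near $-\infty$. This gives
$\V^2\ge(16\pi-2\theta)\D\lambda$ at all very negative times. Together with
\eqref{equpper} we conclude that
\begin{equation}\label{eqsim}
\V^2\sim16\pi\D\lambda\quad\mbox{ and }\quad\ell^2\sim2\D\lambda .
\end{equation}

For large integers $k$ define $t_k$ by $\lambda(t_k)=k\theta$, and put
$\D_k=\D(t_k)=e^{-k\theta}$. By \eqref{eqsim} and \eqref{eqenergy},
\[
\int_{t_{k+1}}^{t_k}\delta\,dt\sim(1-e^{-\theta/2})\sqrt{2\D_kk\theta},\qquad
\int_{t_{k+1}}^{t_k}\delta^2\,dt=2(1-e^{-\theta})\,\D_k .
\]
The Cauchy--Schwarz inequality yields
$t_k-t_{k+1}\ge(1-o(1))\,k\theta\tanh(\theta/4)$. By summation,
\[
|t|\ge(1-o(1))\,\frac{\tanh(\theta/4)}{2\theta}\,\lambda^2 .
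\]
Letting $\theta\to0$ we obtain $\lambda^2\le(8+o(1))|t|$. This proves
\eqref{eqasym}.

\step{The neck}
By \eqref{eqenergy}, the set of $t\le0$ with $\delta^2>\D^{1/2}$ has measure at
most $4\D(0)^{1/2}$. Along any sequence $t_j\to-\infty$ outside this set we
have $\delta\to0$. So the last statement of Proposition
\ref{propstatic}(iii) applies, by \eqref{eqsim}. This completes the proof
of (b).

\medskip
For part (a) we must show that the flow cannot leave the double sphere
quickly. This requires an estimate which does not assume that $\delta$ is
small. We identify $\R^3\setminus\{0\}$ with $\bS^2\times\R$ by means of
$s=\log|x|$, and mark quantities in the product metric $|x|^{-2}dx^2$ by a
tilde. Thus $d\tilde\mu=|x|^{-2}d\mu$ and $\tilde H=|x|H+2\nu_s$, where
$\nu_s=\la x,\nu\ra/|x|$. Put
\[
d(\Sigma)=\Big(\int_\Sigma s^2\,d\tilde\mu\Big)^{1/2}.
\]

\begin{lemma}\label{lemrev}
For $a_0>0$ there are $C<\infty$ and $d_0>0$ with the following property. Let
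$\Sigma\subset\{|s|\le1\}$ be a sphere of revolution about the $x_3$-axis which
does not enclose the origin, with $\W<8\pi$ and $\A\ge a_0$. Then
\[
\D+\int_\Sigma\tilde H^2\,d\tilde\mu\le Cd^2 .
\]
If $d\le d_0$, then $\D\le2\pi$ and $\Sigma\subset\{|s|\le1/2\}$.
\end{lemma}

\begin{proof}
Let $\nu'$ be the component of the unit normal tangent to $\bS^2$, and put
$E=\int|\nu'|^2\,d\tilde\mu$. Norms are taken in $L^2(\tilde\mu)$. We have
$|\tilde\nabla s|=|\nu'|$ and $\tilde\Delta s=\tilde H\nu_s$. Therefore
\begin{equation}\label{eqcyl}
\begin{split}
E&=-\int s\tilde H\nu_s\,d\tilde\mu\le d\,\|\tilde H\|,\\
\W&=\frac14\|\tilde H\|^2+\int\nu_s^2\,d\tilde\mu
=\frac14\|\tilde H\|^2+\tilde\A-E .
\end{split}
\end{equation}
In particular $\|\tilde H\|\le C$. The projection of $\Sigma$ to $\bS^2$ is
connected and rotationally symmetric, so it omits at most two polar caps.
Suppose that it omits a cap of radius $\vartheta_0$, and let $\vartheta$ be the
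distance from its center. The function $G=-\log(1-\cos\vartheta)$ satisfies
$\Delta_{\bS^2}G=1$ for $\vartheta>0$. On $\Sigma$ this gives
\[
\tilde\Delta G=1-\nabla^2G(\nu',\nu')+\tilde H\la\nabla G,\nu'\ra .
\]
Integrating, we obtain
$c\le\tilde\A\le C\vartheta_0^{-2}E+C\vartheta_0^{-1}E^{1/2}$, and hence
$\vartheta_0^2\le CE$. Since the origin is not enclosed, almost every point of
the projection is covered at least twice. The projection does not increase
area, so $\tilde\A\ge8\pi-CE$. Now \eqref{eqcyl} yields
\[
\D+\tfrac14\|\tilde H\|^2\le CE\le Cd\,\|\tilde H\|,
\]
which implies the first claim. On a ball of radius $1/20$ about a point of
$\Sigma$ with $|s|>1/2$, the area and $\int H^2\,d\mu$ are now at most $Cd^2$.
For small $d$ this contradicts \eqref{eqlower}.
\end{proof}

\step{Approximating solutions}
We use the surfaces of Schygulla \cite[Lemma 2.1]{Schy}. Invert a scaled
catenoid at the sphere $\partial B_{\sqrt2}(e_3)$. The result is a sphere of
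class $C^1\cap W^{2,2}$ with $\W=8\pi$, whose two poles touch at $e_3$. As
shown there, moving a pole along the axis in the appropriate direction lowers
the energy to first order, and the surface can then be smoothed. Both
modifications can be made rotationally symmetric and arbitrarily small.

Letting the waist of the catenoid tend to zero, we obtain smooth spheres of
revolution $\Sigma_j$ with $\W<8\pi$. They converge to the double unit sphere,
also in Hausdorff distance. They do not enclose the origin, because the
inversion maps $-e_3$ to $0$ and $e_3$ to $\infty$, and these two points lie
on the same side of the catenoid. In particular $d(\Sigma_j)\to0$.

Let $f_j$ be the flow starting at $\Sigma_j$. By Theorem \ref{thmks} it exists
for all $t\ge0$, and $\D\to4\pi$ as $t\to\infty$. It consists of embedded
spheres of revolution, and by Lemma \ref{lemlength} its area lies between two
positive constants independent of $j$. By continuity, Lemma \ref{lemrev}
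applies as long as $d\le d_0$. Since $\D\le2\pi$ during this period, there is a
first time $T_j<\infty$ with $d=d_0$.

On $[0,T_j]$ we use \eqref{eqvar} with $\psi=s^2|x|^{-2}$. We have
$|\nabla\psi-\psi\vec H|\le C(|s|+|\tilde H|)$, so Lemma \ref{lemrev} shows
that $d$ changes with speed at most $C\delta$. For $0\le t\le t'\le T_j$ it
follows that
\[
|d(t')-d(t)|\le C\sqrt{(t'-t)\,\D(t')}\le C\sqrt{t'-t}\;d(t').
\]
Hence there is $\tau>0$, independent of $j$, such that $d(t)\ge d(t')/2$
whenever $t'-t\le\tau$. As $d(0)\to0$, this implies that $T_j\to\infty$, and
that $d(T_j-T)\ge2^{-1-T/\tau}d_0$ for each fixed $T>0$. On the other hand,
Lemma \ref{lemlength} gives
\[
d(t)\le d(0)+C\Big(\D(t)\log\frac{8\pi}{\D(t)}\Big)^{1/2}.
\]
We conclude that, for each $T>0$ and all large $j$,
\begin{equation}\label{eqslow}
0<c(T)\le\D(f_j(\cdot,t))\le2\pi\quad\mbox{ for }T_j-T\le t\le T_j .
\end{equation}

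\step{Passage to the limit}
Translate time so that $T_j$ becomes $0$, and fix $k\in\mathbb N$. By
\eqref{eqenergy} there are times $t_j\in[-k-1,-k]$ with
$\delta(t_j)^2\le8\pi$. The radii $\varrho_j$ at these times are bounded from
below. Otherwise Lemma \ref{lemneck} would apply; its first case is excluded
by the lower area bound, and its second by \eqref{eqslow}.

The surfaces lie in $\{|s|\le1\}$. By the facts recalled after Theorem
\ref{thmcurv}, a subsequence of the flows therefore converges smoothly, up to
reparametrization, on a short interval following $\lim t_j$. By \eqref{eqslow}
the limit has $\W<8\pi$, so it exists for all later times by Theorem
\ref{thmks}. By continuous dependence, the convergence holds locally on
$[-k+1,\infty)$.

A diagonal sequence yields a Willmore flow of embedded spheres of revolution,
defined for all $t\in\R$, with $\W<8\pi$. At time zero we have $\W\ge6\pi$. By
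Theorem \ref{thmbryant} the flow is not stationary. This proves (a), and the
proof of Theorem \ref{thmmain} is complete. \qed

\section{Applications}\label{secappl}

Corollary \ref{corliouville} is immediate from Theorem \ref{thmmain}. We now
turn to the time of convergence in Theorem \ref{thmks}.

\begin{theorem}[time of convergence]\label{thmtime}
There are constants $c>0$ and $C<\infty$ such that the Willmore flow of every
sphere $f_0$ with $\A(f_0)=8\pi$ and $\W(f_0)<8\pi$ satisfies
\[
\E(f(\cdot,t))\le4\pi\,e^{-c(t-T)}\quad\mbox{ for }
t\ge T:=C\log^2\frac{8\pi}{\D(f_0)} .
\]
Conversely, there are spheres $f_0$ of area $8\pi$ with $0<\D(f_0)\to0$ whose
flows satisfy $\E>4\pi$ up to the time $(\frac18-o(1))\log^2(1/\D(f_0))$.
\end{theorem}

\begin{proof}
By Lemma \ref{lemlength} the area stays bounded. Hence \eqref{eqgrad} gives
\[
\frac{d}{dt}\D\ge c\,\frac{\E\D}{\log(8\pi/\D)} .
\]
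As long as $\D\le2\pi$ we have $\E\ge4\pi$, and thus
$\frac{d}{dt}\log^2(8\pi/\D)\le-c$. Therefore $\D\ge2\pi$ from time $T$ on, and
then $\frac{d}{dt}\E\le-c\,\E$.

For the converse, take the solution of Theorem \ref{thmmain}(a), scaled to
$r=1$. Let $f_0$ be its surface at time $t\to-\infty$, dilated by a factor
$1+o(1)$ to have area $8\pi$. The flow of $f_0$ has $\E>4\pi$ during the time
$(1-o(1))|t|$, and $|t|\sim\lambda^2/8$ by \eqref{eqasym}.
\end{proof}

Finally, the ancient solution shows that our gradient estimates are sharp.

\begin{theorem}[optimality]\label{thmsharp}
Along every solution as in Theorem {\rm\ref{thmmain}(b)} we have
\[
\liminf_{t\to-\infty}\ \frac{\A^2\delta^2\log(1/\D)}{\D}=512\pi^2 .
\]
In particular, the logarithm in \eqref{eqgrad} cannot be replaced by a function
of smaller order as $\D\to0$.
\end{theorem}

\begin{proof}
The quotient is scale invariant, so we may assume that $r=1$ and $\A\to8\pi$.
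We saw in Section \ref{secmain} that $\liminf\lambda\delta^2/\D\ge8$. If this
inequality were strict, then \eqref{eqlambda} would contradict
$\lambda^2\sim8|t|$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS} S.~Angenent, P.~Daskalopoulos and N.~\v Se\v sum,
\emph{Unique asymptotics of ancient convex mean curvature flow solutions},
J. Differential Geom. \textbf{111} (2019), 381--455.

\bibitem{Bernard} Y.~Bernard, \emph{Noether's theorem and the Willmore
functional}, Adv. Calc. Var. \textbf{9} (2016), 217--234.

\bibitem{Blatt} S.~Blatt, \emph{A singular example for the Willmore flow},
Analysis \textbf{29} (2009), 407--430.

\bibitem{Bryant} R.~Bryant, \emph{A duality theorem for Willmore surfaces},
J. Differential Geom. \textbf{20} (1984), 23--53.

\bibitem{CS} J.~Chen and A.~Sun, \emph{Mean curvature flow with multiplicity 2
convergence in $\R^3$}, arXiv:2312.17457.

\bibitem{CFS} R.~Chill, E.~Fa\v sangov\'a and R.~Sch\"atzle, \emph{Willmore
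blowups are never compact}, Duke Math. J. \textbf{147} (2009), 345--376.

\bibitem{DHS} P.~Daskalopoulos, R.~Hamilton and N.~\v Se\v sum,
\emph{Classification of ancient compact solutions to the Ricci flow on
surfaces}, J. Differential Geom. \textbf{91} (2012), 171--214.

\bibitem{JM} L.~Jorge and W.~Meeks, \emph{The topology of complete minimal
surfaces of finite total Gaussian curvature}, Topology \textbf{22} (1983),
203--221.

\bibitem{KL} E.~Kuwert and Y.~Li, \emph{Asymptotics of Willmore minimizers with
prescribed small isoperimetric ratio}, SIAM J. Math. Anal. \textbf{50} (2018),
4407--4425.

\bibitem{KS01} E.~Kuwert and R.~Sch\"atzle, \emph{The Willmore flow with small
initial energy}, J. Differential Geom. \textbf{57} (2001), 409--441.

\bibitem{KS02} E.~Kuwert and R.~Sch\"atzle, \emph{Gradient flow for the
Willmore functional}, Comm. Anal. Geom. \textbf{10} (2002), 307--339.

\bibitem{KS04} E.~Kuwert and R.~Sch\"atzle, \emph{Removability of point
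singularities of Willmore surfaces}, Ann. of Math. \textbf{160} (2004),
315--357.

\bibitem{KSch} E.~Kuwert and J.~Scheuer, \emph{Asymptotic estimates for the
Willmore flow with small energy}, arXiv:1906.02454.

\bibitem{LY} P.~Li and S.-T.~Yau, \emph{A new conformal invariant and its
applications to the Willmore conjecture and the first eigenvalue of compact
surfaces}, Invent. Math. \textbf{69} (1982), 269--291.

\bibitem{MBS} E.~M\"ader-Baumdicker and J.~Seidel, \emph{The Willmore energy
landscape of spheres and avoidable singularities of the Willmore flow},
arXiv:2506.23359.

\bibitem{MRS} A.~Malchiodi, M.~Rupflin and B.~Sharp, \emph{\L ojasiewicz
inequalities near simple bubble trees}, arXiv:2007.07017.

\bibitem{Oss} R.~Osserman, \emph{A survey of minimal surfaces}, Dover, 1986.

\bibitem{Riviere} T.~Rivi\`ere, \emph{Analysis aspects of Willmore surfaces},
Invent. Math. \textbf{174} (2008), 1--45.

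\bibitem{Rupflin} M.~Rupflin, \emph{\L ojasiewicz inequalities for almost
harmonic maps near simple bubble trees}, arXiv:2101.05527.

\bibitem{SSW} C.~Scharrer, M.~Schlierf and A.~West, \emph{Bubble classification
of immersions at the boundary of the moduli space with $8\pi$ Willmore energy},
arXiv:2604.05932.

\bibitem{Schy} J.~Schygulla, \emph{Willmore minimizers with prescribed
isoperimetric ratio}, Arch. Ration. Mech. Anal. \textbf{203} (2012), 901--941.

\bibitem{Simon} L.~Simon, \emph{Existence of surfaces minimizing the Willmore
functional}, Comm. Anal. Geom. \textbf{1} (1993), 281--326.

\bibitem{Simonett} G.~Simonett, \emph{The Willmore flow near spheres},
Differential Integral Equations \textbf{14} (2001), 1005--1014.

\end{thebibliography}

\end{document}
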